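\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Proj}{\mathbb P}
\newcommand{\J}{\mathbb J}
\newcommand{\D}{\mathbb D}
\newcommand{\sfJ}{\mathsf J}
\newcommand{\sfe}{\mathsf e}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\unit}{\mathbf 1}
\newcommand{\hGamma}{\widehat\Gamma}
\newcommand{\End}{\operatorname{End}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ov}{\overline}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

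\begin{document}

\title{Global $tt^*$-geometry of Fano manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14N35, 53D45; Secondary 32G20, 12H25, 53C07}

\begin{abstract}
We study the $tt^*$-equations for the small quantum cohomology of an
arbitrary Fano manifold. A positive definite solution with the asymptotics
predicted by the quantum connection exists over the whole K\"ahler moduli
space if and only if that connection is completely reducible. This is the
case when the small quantum cohomology is generically semisimple, and in
dimension at most three. The proof rests on a stability theorem for all
Fano manifolds, which we obtain $p$-adically. Stability also shows that a
Laurent polynomial with the correct period computes the Hodge filtration
on the corresponding part of the quantum connection, and polarizes it
along the entire anticanonical line.
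\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a Fano manifold of dimension $n$, and let $H$ be its even
cohomology with complex coefficients. The small quantum product $\circ_q$
on $H$ depends algebraically on a point $q$ of the K\"ahler moduli space
$\cM=H^2(X,\Z)\otimes\C^*$. With a basis $\{\xi_i\}$ of $H^2(X,\Z)$, put
\[
C=\sum_i(\xi_i\circ_q)\frac{dq_i}{q_i},\qquad U(q)=c_1(X)\circ_q,\qquad
\mu|_{H^{2k}}=k-\frac n2 .
\]
The quantum connection consists of the flat connections $d+C/z$ and the
operator
\begin{equation}\label{eq:qde}
\nabla=z\partial_z+\mu-U(q)/z,
\end{equation}
which commutes with them. A Hermitian metric $h$ on $H\times\cM$, with
Chern connection $D$, solves the \emph{$tt^*$-equations} if
\begin{equation}\label{eq:tt}
DC=0,\qquad D^2+[C,C^\dagger]=0 .
\end{equation}
Cecotti and Vafa \cite{CV1,CV2} argued that the ground states of the sigma
model give a solution which is smooth and positive definite everywhere.
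A related expectation is that quantum cohomology is a noncommutative Hodge
structure \cite{KKP}.

Iritani \cite{Ir} showed that a suitable real structure on the quantum
connection, such as the one given by the $\hGamma$-class, produces a
solution near the large radius limit. The global results in the
literature depend on special features of $X$. Toric manifolds and their
complete intersections are treated through explicit mirrors
\cite{Sab,Ir,Ir2,RS,MoGKZ}, and projective spaces also through the Toda
equations \cite{GL,Gu}. Over a Riemann surface, Li and Mochizuki
\cite{LM} solve \eqref{eq:tt} when $C$ is generically regular semisimple.

Here we treat an arbitrary Fano manifold. We call $t\mapsto qt^{c_1}$,
$t\in\C^*$, the \emph{Euler orbit} of $q$. The exponents of
\eqref{eq:qde} at $z=\infty$ and $z=0$ predict the growth of $h$ as
$t\to0$ and $t\to\infty$. A metric with this growth will be called
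\emph{admissible} (Definitions \ref{def:adm} and \ref{def:admM}). We say
that the quantum connection is \emph{completely reducible} if
$H=\bigoplus_aH_a$, where each $H_a$ is preserved by $\mu$ and $C$, and
the equation \eqref{eq:qde} on $H_a$ is irreducible over $\C(z)$ for at
least one $q$.

\begin{theorem}[Theorems \ref{thm:stable} and \ref{thm:global}]
\label{thm:A}
Let $X$ be a Fano manifold.

{\rm (i)} For every $q\in\cM$ and every irreducible subquotient of
\eqref{eq:qde}, the corresponding $tt^*$-equations have an admissible
solution on the entire Euler orbit of $q$. It is unique up to a positive
constant.

{\rm (ii)} The equations \eqref{eq:tt} have an admissible solution on all
of $\cM$ if and only if the quantum connection is completely reducible.
In that case the quantum product and the Poincar\'e pairing are part of a
positive definite Cecotti--Vafa structure over $\cM$.
\end{theorem}

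A \emph{Laurent mirror} of $X$ is a Laurent polynomial $f$ such that the
constant term of $e^{tf}$ is the quantum period of $X$, up to a factor
$e^{at}$. We call it \emph{positive} if it has $n$ variables and
non-negative coefficients, and its Newton polytope contains $0$ in the
interior.

\begin{corollary}[Section \ref{subsec:examples}]\label{cor:B}
The small quantum cohomology of $X$ carries a positive definite
Cecotti--Vafa structure over all of $\cM$ in each of the following cases:
\begin{itemize}
\item[(a)] $(H,\circ_q)$ is semisimple for some $q$;
\item[(b)] $H$ is generated by divisors and $X$ has a positive Laurent
mirror;
\item[(c)] $\dim X\le3$.
\end{itemize}
\end{corollary}

A solution of \eqref{eq:tt} determines a flat connection, and one expects
this to be the quantum connection. The next theorem deduces this, on the
anticanonical line $t^{c_1}$, from the equality of a single pair of power
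series. Laurent mirrors exist for all Fano threefolds \cite{CCGK,Prz},
and for every $X$ which contains a monotone Lagrangian torus \cite{To}.

\begin{theorem}[Section \ref{sec:mirror}]\label{thm:C}
Suppose that $X$ has a Laurent mirror. Let $G'$ be an irreducible
subquotient of \eqref{eq:qde} at $q=1$ which occurs in the minimal
differential equation of the quantum period.

{\rm (i)} The lattice in $G'$ induced by $H[z]$ is the Brieskorn lattice
of the mirror, up to a power of $z$. It is pure and polarized along the
entire anticanonical line.

{\rm (ii)} If $G'=H'[z^{\pm1}]$ for a subspace $H'\subset H$ on which the
Poincar\'e pairing is non-degenerate, the polarization comes from a real
structure compatible with the Stokes structure. One can take $H'=H$ when
$H$ is spanned by the powers of $c_1(X)$ and the mirror is positive.
\end{theorem}

We do not prove that complete reducibility holds for every Fano manifold,
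and we do not identify our real structures with the $\hGamma$-real
structure. We do show that any real structure which is pure and polarized
along an Euler orbit gives an admissible metric (Proposition
\ref{prop:KH}). So the solutions of Theorem \ref{thm:A} are the only
candidates.

The main step is to prove that the Higgs bundle of an irreducible
subquotient is stable. Since $U(q)$ need not be diagonalizable, this is an
inequality between exponents at the two singular points of
\eqref{eq:qde}. We obtain it from a $p$-adic Frobenius structure. Such a
structure was conjectured by Bai, Pomerleano and Seidel \cite{BPS}; we
derive the version we need from the quantum Riemann--Roch theorem of
Givental and Tonita \cite{GT,Gi}. The use of quantum $K$-theory at roots
of unity for this purpose appears in \cite{Sm}, and reduction modulo $p$
was applied to \eqref{eq:qde} in \cite{Chen,PS}. That Frobenius
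periodicity forces semistability is a principle of Lan, Sheng and Zuo
\cite{LSZ}. To pass from Euler orbits to $\cM$, we take Mochizuki's
pluri-harmonic metrics for $\lambda d+C$ and let $\lambda$ tend to $0$.

Section \ref{sec:lattice} introduces stability for a general lattice.
Section \ref{sec:frob} constructs the Frobenius structure, and Section
\ref{sec:stable} proves stability. In Section \ref{sec:global} we solve
\eqref{eq:tt} over $\cM$, postponing one estimate to the Appendix.
Section \ref{sec:mirror} treats real structures and examples.

\section{Lattices and their Higgs bundles}\label{sec:lattice}

\subsection{Definition}
Let $\cL$ be a free $\C[z]$-module of finite rank with a connection
$\nabla=\nabla_{z\partial_z}\colon\cL\to z^{-1}\cL$. Put
$G=\cL[z^{-1}]$ and $E=\cL/z\cL$, and let $U\in\End(E)$ be induced by
$-z\nabla$. The completion of $\cL$ at $0$ splits uniquely into
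\emph{blocks} $R_u$, which are preserved by $z\nabla$ and lift the
generalized eigenspaces $E_u$ of $U$.

\begin{definition}
We call $\cL$ a \emph{lattice} if $\nabla$ is regular at $\infty$ with
rational exponents, and $\nabla+u/z$ is regular with rational exponents on
each $R_u[z^{-1}]$.
\end{definition}

Expand $s\in G$ at $0$ in generalized eigenvectors of the operators
$\nabla+u/z$, and let $v_0(s)$ be the least eigenvalue that occurs. Expand
it at $\infty$ in generalized eigenvectors of $\nabla$, and let
$v_\infty(s)$ be the greatest one. For $\phi\in E$, let $v_0(\phi)$ be the
maximum of $v_0$, and $v_\infty(\phi)$ the minimum of $v_\infty$, over the
lifts of $\phi$ to $\cL$. This gives two filtrations of $E$, whose jumps
are the usual spectra at $0$ and $\infty$. For a subspace $V\subset E$ we
write $v_0(V)$ and $v_\infty(V)$ for the sums of the jumps of the induced
filtrations, and put
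\[
\deg V=v_0(V)-v_\infty(V).
\]
Optimal lifts of a basis of $E$ adapted to $v_0$ form a basis
$e_j\in R_{u_j}$ of the completion. With $\alpha_j=v_0(e_j)$,
\begin{equation}\label{eq:adapted}
\nabla e_j=(\alpha_j-u_j/z)e_j+\sum_{i}\sum_{k\ge-1}N_{ijk}z^ke_i .
\end{equation}
Here $N_{ijk}=0$ unless $u_i=u_j$ and $k+\alpha_i\ge\alpha_j$, and the
terms with equality form a nilpotent matrix. In the same way, optimal
lifts for $v_\infty$ form a basis of $\cL$. The constant term of the trace
of the connection matrix is $v_0(E)$ in the first basis and $v_\infty(E)$
in the second. Hence $\deg E=0$.

\begin{definition}
A lattice is \emph{semistable} if $\deg V\le0$ for all $U$-invariant
subspaces $0\ne V\subsetneq E$, and \emph{stable} if these inequalities
are strict.
\end{definition}

A subconnection $G'\subset G$ has the lattice $\cL'=\cL\cap G'$, and
$G/G'$ has the lattice $\cL''=\cL/\cL'$. Part (ii) below is the analogue
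of Simpson's uniqueness of a Hodge filtration with stable graded object
\cite{Si3}.

\begin{lemma}\label{lem:basic}
{\rm (i)} If $\cL$ is semistable, then $E'\subset E$ has degree $0$, and
the filtrations of $E'$ and $E''$ are induced by those of $E$.

{\rm (ii)} If $\cL_1$ is stable, $\cL_2$ is semistable and
$\cL_1[z^{-1}]=\cL_2[z^{-1}]$, then $\cL_2=z^k\cL_1$ for some $k$.
\end{lemma}

\begin{proof}
A morphism of lattices does not decrease $v_0$ and does not increase
$v_\infty$. So the degree of $E'$ as a subspace of $E$ is at least its own
degree, which is $0$. Equality must hold, and then the filtrations agree.
The same comparison applies to $E/E'\to E''$. For (ii), choose $k$ so that
$z^k\cL_1$ lies in $\cL_2$ but not in $z\cL_2$. If the resulting map
$E_1\to E_2$ had a kernel $V\neq0$, its image would have degree at least
$-\deg V>0$. So it is bijective.
\end{proof}

\subsection{Admissible metrics}
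For $\lambda\in\C$, pull $\cL$ back by $t\mapsto z=\lambda/t$. The operator
$-\lambda\nabla$ defines a $\lambda$-connection $\D^\lambda$ on this bundle
over $\C^*$. For $\lambda=0$ we get the Higgs bundle
$(E\times\C^*,U\,dt)$. In quantum cohomology
$U(qt^{c_1})=t^{1-\mu}U(q)t^\mu$, so the gauge transformation $t^{-\mu}$
identifies $\D^\lambda$ with the restriction of $\lambda d+C$ to the Euler
orbit. (For odd $n$ this involves a harmless scalar $t^{1/2}$.)

\begin{definition}\label{def:adm}
A metric on $E\times\C^*$ is \emph{admissible} if it depends only on $|t|$
and has the following growth. For a basis $\{\phi_j\}$ adapted to
$v_\infty$, the Gram matrix of $\{t^{v_\infty(\phi_j)}\phi_j\}$ and its
inverse have norm $|t|^{o(1)}$ as $t\to0$. The same holds with $v_0$ in
place of $v_\infty$ as $t\to\infty$.
\end{definition}

Purity and polarization \cite[Section 2.3]{Ir} use a real structure
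$\kappa$ only through the flat sesquilinear pairing $(\kappa\,\cdot,\cdot)$,
and make sense for any such pairing \cite{Sab}. We call $\cL$ a
\emph{Hodge lattice} if some flat sesquilinear pairing makes all its
rescalings $z\mapsto z/t$ pure and polarized. We then obtain a harmonic
metric on $(E\times\C^*,U\,dt)$, that is, a solution of \eqref{eq:tt}.
Adding a rational constant to $\nabla$ preserves this property.

\begin{proposition}\label{prop:KH}
{\rm (i)} A stable lattice has an admissible harmonic metric, unique up to
a positive constant.

{\rm (ii)} If there is an admissible harmonic metric, then $\cL$ is
semistable. Moreover every invariant subspace of degree $0$ has an
invariant complement, compatibly with both filtrations.

{\rm (iii)} The harmonic metric of a Hodge lattice is admissible.
\end{proposition}

\begin{proof}
The frames in Definition \ref{def:adm} extend $(E\times\C^*,U\,dt)$ to a
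good filtered Higgs bundle on $(\Proj^1,\{0,\infty\})$, by
\eqref{eq:adapted}. The subbundle $V\times\C^*$ has degree $\deg V$. Any
Higgs subbundle degenerates, under the scaling of $t$, to a subsheaf of the
same rank and degree whose saturation has this form. So our stability is
the usual one. Now (i) and (ii) are the Kobayashi--Hitchin correspondence
\cite{BB,MoKH}: a good filtered Higgs bundle of degree $0$ has an adapted
harmonic metric exactly when it is polystable; the metric is unique up to
a constant in the stable case; and subbundles of degree $0$ split off
orthogonally. Invariance under rotation follows from uniqueness.

In (iii) the eigenvalues of the Higgs field are exactly $u\,dt$. We use
Mochizuki's canonical prolongation \cite[Chapter 11]{MoW}, \cite{MoT}. It
extends the family $\D^\lambda$ to a locally free filtered bundle on
$\C\times\Proj^1$ whose restriction to $\lambda=0$ is the filtration by
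growth. Up to the exponential factors, $\D^\lambda$ is logarithmic, and its
residue in weight $a$ is $-\lambda a$ plus a nilpotent operator. The
prolongation is equivariant under simultaneous rotation of $\lambda$ and
$t$. So near $(\lambda,t)=(0,\infty)$ and $(0,0)$ it has frames of the form
$t^{m_j}s_j(\lambda/t)$. In the first case the $s_j$ are a basis of $\cL$
near $z=0$. In the second they are a basis of $\cL$, by regularity at
$\infty$. The condition on the residues says that these bases are adapted
to $v_0$ and $v_\infty$, with the weights of Definition \ref{def:adm}.
\end{proof}

\section{A Frobenius structure on the quantum connection}\label{sec:frob}

In this section we replace $q$ by the Novikov variable $Q$. Put
$|d|=c_1(X)\cdot d$ and $\rho=c_1(X)\cup{}$. The operator
\[
\J(Q,z)\phi=\phi+\sum_{d\neq0}\sum_i
\Bigl\langle\phi,\frac{\phi_i}{z-\psi}\Bigr\rangle_{0,2,d}\phi^i\,Q^d
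\]
satisfies $\J\circ\nabla=\nabla^0\circ\J$, where
$\nabla^0=z\partial_z+\mu-\rho/z$. Its analogue at a point $\tau$ of the big
quantum cohomology is written $\J_\tau$; see \cite[Section 3]{Ir}. We give
$Q^d$, $z$ and $H^{2k}$ the degrees $|d|$, $1$ and $k$. Then $\J$ has degree
$0$.

Fix a homogeneous rational basis of $H$, which defines $p$-adic norms. From
now on $p$ is a sufficiently large prime,
\[
\epsilon=p^{-1/(p-1)},\qquad z'=p!\,z^p,
\]
and $c$ denotes positive constants independent of $p$.

\begin{proposition}\label{prop:frob}
There is an operator $\Phi(Q,z)$ over $\Q_p$ such that
\begin{gather}
\nabla\circ\Phi=\Phi\circ\bigl(z\partial_z+p\mu-pU(Q^p)/z'\bigr),
\label{eq:intertwine}\\
z^\mu\Phi z^{-p\mu}=\sum_d\Phi_dQ^dz^{-|d|},\qquad
\Phi_0\in GL(H_{\Z_p}),\qquad \|\Phi_d\|\le p^{c|d|/p^2}.\notag
\end{gather}
\end{proposition}

\subsection{Quantum $K$-theory}
Identify $K^0(X)\otimes\Q$ with $H_\Q$ by the Chern character. For bases
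$\{\gamma_i\}$, $\{\gamma^i\}$ dual under $\chi(\cdot\otimes\cdot)$, put
\[
\J^K(Q,x)\phi=\phi+\sum_{d\ne0}\sum_i
\chi\Bigl(X_{0,2,d},\mathcal O^{\rm vir}\otimes{\rm ev}_1^*\phi\otimes
\frac{{\rm ev}_2^*\gamma_i}{1-xL_2}\Bigr)\gamma^i\,Q^d .
\]
The coefficient $\J^K_d$ of $Q^d$ is a rational function of $x$ with poles
at roots of unity. Its Taylor coefficients at $0$ are $p$-integral,
because Euler characteristics are integers.

Below, $\delta$ runs over the Chern roots of $X$, and factors independent
of $\delta$ are omitted from characteristic classes. The Euler--Maclaurin
expansion of $\sum_{k\ge1}F(\delta+k\ell)$ is
\[
\Sigma_\ell F=\sum_{j\ge0}\frac{B_j}{j!}(-\ell\partial_\delta)^{j-1}F,
\qquad \partial_\delta^{-1}=\int_0^\delta .
\]
Put $s(\delta)=\log(\delta/(1-e^{-\delta}))$, $S=\partial_\delta^{-1}s$ and
$\tau^\circ=\sum_\delta S(\delta)\in H^{\ge4}$, and define
\[
\Delta(z)=\exp\sum_\delta\Sigma_zs=e^{-\tau^\circ/z}\Delta_+(z),\qquad
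\Delta_+\in H_\Q[\![z]\!].
\]

\begin{theorem}[{\cite{GT}, \cite[Theorem 1]{Gi}}]\label{thm:GT}
{\rm (a)} There is $\tau\in H_\Q[\![Q]\!]$, with constant term $\tau^\circ$,
such that the expansions of the columns of $\J^K(Q,e^{-z})$ at $z=0$ lie in
$T=\Delta(z)\J_\tau(Q,z)H[\![z,Q]\!]$.

{\rm (b)} Let $\zeta$ be a primitive $m$th root of unity, and
$\ell=-\log x^m$. The expansions of the columns at $x=\zeta$ lie in the
$\Q(\zeta)[\![\ell,Q]\!]$-span of $\Delta_\zeta\Psi^m(T)$. Here $\Psi^m$
multiplies $H^{2k}$ by $m^k$ and substitutes $Q\mapsto Q^m$,
$z\mapsto m\ell$. The invertible power series $\Delta_\zeta$ in $\ell$ is
the asymptotic expansion of
\[
b\prod_\delta\prod_{k\ge1}
\frac{1-x^{m^2k}e^{-m\delta}}{1-x^ke^{-\delta}} .
\]
\end{theorem}

This is the cited theorem for an infinitesimal first input, the other
inputs being zero. In \cite{Gi}, $b$ is the factor
$\prod_\delta(1-e^{-m\delta})/m(1-e^{-\delta})$ which corresponds to $k=0$.
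We use only that, for $m=p$, it is a $p$-integral class in $1+H^{\ge2}$.
So it does not matter where the product starts.

\subsection{Proof of Proposition \ref{prop:frob}}
We shall twice use Birkhoff factorization in the following form. Let
$Z=1+\sum_{d\neq0}Z_dQ^d$, where each $Z_d$ is meromorphic on a closed
$p$-adic disc with a pole only at the centre. Then $Z=Z_-Z_+$ uniquely,
with $Z_--1$ a series of principal parts and $Z_+$ holomorphic. If
$\|Z_d\|\le A^{|d|}$ on the boundary circle, then $Z_\pm$ satisfy the same
bound, by induction on $|d|$.

{\bf (Step 1)} Put $\sfJ=e^{-\tau^\circ/z}\J_\tau=1+O(1/z)$. An insertion
$Q^d\phi$ with $\phi\in H^{2k}$ raises the degree by $|d|+k-1$. As $X$ is
Fano, all terms of $\sfJ$ have degree $\ge0$. The part of degree $0$ is
$e^{u_0/z}\J$, where $u_0$ is a combination of the $Q^d$ with $|d|=1$. For
these $d$ the curves of class $d$ do not cover $X$, so $\J^K_d\unit$ has
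rank $0$. By (a) this gives $u_0=0$.

It follows that $\sfJ_d$ has a pole of order at most $|d|+n$. By Theorem
\ref{thm:GT}, $\J^K_d$ has a pole of order at most $(n+1)|d|/m$ at a
primitive $m$th root of unity. It is thus a $p$-integral polynomial divided
by cyclotomic polynomials with these exponents. Put $w=1-x$, and consider
the circles $|w|=\epsilon^3$ and $|w|=\epsilon^{3/p}$. The $p$th cyclotomic
polynomial has norm $|p|$ on the first and $|w|^{p-1}$ on the second. For
$m=p^k$ with $k\ge2$ the norm is $|p|$ on both, and for the other $m>1$ it
is $1$. Therefore
\begin{equation}\label{eq:JK}
\|\J^K_d\|\le\epsilon^{-c|d|}\ \text{ on }|w|=\epsilon^3,\qquad
\|\J^K_d\|\le\epsilon^{-c|d|/p}\ \text{ on }|w|=\epsilon^{3/p}.
\end{equation}
We have $|B_j/j!|\le\epsilon^{-j}$, and hence
$|s^{(k)}(0)|\le\epsilon^{-k}$. So $\Delta_+^{\pm1}$ converge for
$|z|\le\epsilon^3$, with norm at most $\epsilon^{-c}$. By (a), $\sfJ$ is the
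negative Birkhoff factor of $\Delta_+^{-1}\J^K\Delta_+$. Hence
\begin{equation}\label{eq:crude}
\text{the coefficients of $\sfJ_d$ have norm at most $\epsilon^{-c|d|}$.}
\end{equation}

{\bf (Step 2)} We work on the disc $|w|\le\epsilon^{3/p}$. The roots of
unity in it are the $p$th roots, and they are the zeros of
$\ell=-\log x^p$. Put
\begin{gather*}
\beta=\prod_{j=1}^{p-1}(1-x^{-j}),\qquad
F(\delta)=s(\delta)-\sum_{j=1}^{p-1}
\log\frac{1-x^{-j}e^{-\delta}}{1-x^{-j}},\\
\Gamma=b\exp\sum_\delta
\Bigl(\Sigma_\ell F+\frac{S(\beta\delta)}{\beta\ell}\Bigr).
\end{gather*}
Then $\beta$ is $w^{p-1}$ times a unit of norm $1$, and $\beta(\zeta)=p$ at
each primitive $p$th root $\zeta$. The functions $w^kF^{(k)}(0)$ are
holomorphic of norm at most $\epsilon^{-k}$, and
$|\ell/w|\le\epsilon^{3-3/p}<\epsilon^2$. So the series defining $\Gamma$
converges. Only its term $j=0$ has a pole at $\zeta$. There
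$F(\delta)=s(p\delta)$, so this pole cancels that of
$S(\beta\delta)/\beta\ell$. Thus $\Gamma^{\pm1}$ are holomorphic for
$w\neq0$, and have norm at most $\epsilon^{-c}$ on the boundary. Their
components in $H^{2k}$ have poles of order at most $k$ at $w=0$. Define
\[
Y=\Gamma\,\beta^\mu\,\sfJ(Q^p,\beta\ell)\,\beta^{-\mu}\,\Gamma^{-1}.
\]
By \eqref{eq:crude}, $\|Y_d\|\le\epsilon^{-c|d|/p}$ on the boundary.

{\bf (Step 3)} We claim that $Y^{-1}\J^K$ has no pole at $\zeta$. The
operators $z^k(\nabla^0)^k$ preserve $\J_\tau H[\![z,Q]\!]$. For
$\nu=1+O(z)$, this module is therefore also preserved by
\[
f(z)\longmapsto\sum_k\frac{(\log\nu)^k}{k!}(\nabla^0)^kf
=\nu^{-\rho/z}\nu^\mu f(\nu z).
\]
Take $z=p\ell$ and $\nu=\beta/p$. We find that the columns of
\[
\Delta_\zeta\,\Psi^p(\Delta)\,\nu^{-\rho/\ell}\,
\beta^\mu\,\J_{\tau}(Q^p,\beta\ell)\,\beta^{-\mu}
\]
span the module in Theorem \ref{thm:GT}(b). Grouping the factors of the
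denominator in sets of $p$ gives
\[
\Delta_\zeta\Psi^p(\Delta)\sim b\prod_\delta\prod_{k\ge1}
\frac{p(\delta+k\ell)}{\prod_{j=0}^{p-1}(1-x^{-j}e^{-\delta-k\ell})}
\sim b\exp\sum_\delta\Sigma_\ell(F-\log\nu).
\]
The last expression equals $\nu^{\rho/\ell}\,b\exp\sum_\delta\Sigma_\ell F$.
So the matrix above is $Y$, and the claim follows.

{\bf (Step 4)} By \eqref{eq:JK} and Steps 2 and 3, the negative Birkhoff
factor $Z_-$ of $Y^{-1}\J^K$ in the variable $w$ satisfies
$\|(Z_-)_d\|\le\epsilon^{-c|d|/p}$. By (a) it is also the negative factor
of the expansion of $Y^{-1}\Delta_+\sfJ\Delta_+^{-1}$ at $w=0$. All terms
of this expansion have degree $\ge0$. We take the part of degree $0$, where
$w$ may be replaced by $z$. The leading terms of $\beta$ and $\beta\ell$
are $(p-1)!\,z^{p-1}$ and $z'$, so we obtain
\[
Z_0=A\,\J(Q^p,z')^{-1}A^{-1}\,\J(Q,z),\qquad
A=\Gamma_0\,(p-1)!^{\,\mu+n/2}z^{(p-1)\mu}.
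\]
Here $\Gamma_0$ is the part of $\Gamma$ of degree $0$. Its coefficients lie
in $\Q_p$ and have norm at most $\epsilon^{-c}<p$, so they are integral.
The terms of $Z_0$ with $|d|<p$ are those of $\J$. The others contain only
negative powers of $z$, by homogeneity. So $Z_0$ is its own negative
factor, and is therefore the part of $Z_-$ of degree $0$. Hence
\[
\Phi=Z_0^{-1}A=\J(Q,z)^{-1}A\,\J(Q^p,z')
\]
satisfies the required bounds. Finally, $\Gamma_0$ commutes with
$\nabla^0$. Thus $A^{-1}\nabla^0A=z\partial_z+p\mu-p\rho/z'$, which gives
\eqref{eq:intertwine}. \qed

\section{Stability of the quantum cohomology}\label{sec:stable}

Write $G_q$ for $H[z^{\pm1}]$ with the connection \eqref{eq:qde}. For the
submodule $H[z]$ we have $E=H$, and $v_\infty(\phi)$ is the greatest
eigenvalue of $\mu$ which occurs in $\phi$.

\begin{theorem}\label{thm:stable}
For every Fano manifold and every $q\in\cM$, the module $H[z]$ is a
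semistable lattice. The lattice which it induces in any irreducible
subquotient of $G_q$ is stable.
\end{theorem}

Together with Proposition \ref{prop:KH}, this gives Theorem
\ref{thm:A}(i). The proof occupies this section. Let $\cR\subset\C$ be a
finitely generated ring containing the coordinates of $q^{\pm1}$, the
eigenvalues $u$ of $U(q)$, the inverses of their differences, and the
finitely many other numbers used below.

{\bf (Step 1)} We show that $H[z]$ is a lattice, following the argument of
\cite{Chen} for $q=1$. The operators $\Phi^{\pm1}$ are $p$-integral in
degrees $|d|<p^2/c$, and $U(Q^p)^p$ vanishes in these degrees. By
\eqref{eq:intertwine}, in this range the $p$-curvature
$\psi=\nabla^p-\nabla$ is conjugate modulo $p$ to $-z^{-p}U(Q^p)$. Let
$\chi$ be the characteristic polynomial of $U(Q^p)$. The matrix
$\chi(-z^p\psi)$ involves only degrees $|d|\le cp$, so it vanishes modulo
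$p$. Now specialize to any closed point of $\operatorname{Spec}\cR$ of large
characteristic. Since $-z^p\psi\equiv U^p$ modulo $z$, the $p$-curvature
$\psi+u^pz^{-p}$ of $\nabla+u/z$ is nilpotent on $R_u$. By Katz's theorem
\cite[Section 13]{Ka}, whose proof is local, $\nabla+u/z$ is regular with
rational exponents. At $\infty$ the claim follows from
$\J\circ\nabla=\nabla^0\circ\J$.

{\bf (Step 2)} For infinitely many $p$ there is an embedding
$\cR\subset\Z_p$ \cite{Ca}. We let $p\to\infty$ through such primes. Put
$r=p^{1/p^{3/2}}$, so that $r^p=p^{o(1)}$. Let $\cA$ be the Banach algebra
of Laurent series over $\Q_p$ which converge on $|z|=r$. Let $\cA_+$ and
$\cA_-$ be the subalgebras of power series in $z$ and in $1/z$. At $Q=q$
the series $z^\mu\Phi z^{-p\mu}$ and its inverse have entries in $\cA_-$
and norm $1$.

We replace $U(q^p)$ by $U(q)$ in \eqref{eq:intertwine}. Write
$q^p=q\exp(p\xi)$ with $\xi\in H^2(X,\Z_p)$. Parallel transport for
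$d+C/z'$ between these points is given by the exponential of
$\pm p(\partial_\xi+(\xi\circ)/z')$. After conjugation by $z^{p\mu}$, this
operator involves no positive powers of $z$. It is then a unit times
$\xi\cup{}$, plus a term of norm at most $r^{-p}$. So its $k$th power has
norm at most $r^{-p\lfloor k/(n+1)\rfloor}$. Since $|k!|\ge\epsilon^k$, and
$|k!|=1$ for $k<p$, the exponential converges and has norm $1$. Composing
with it, we obtain a new $\Phi$ with the same bounds and with
\begin{equation}\label{eq:pull}
\nabla\bigl(\Phi\,f(z')\bigr)=p\,\Phi\,(\nabla f)(z'),
\end{equation}
where both connections are taken at $q$.

We also need Dwork's exponential $\sfe_u=\exp(u/z-u/z')$. It is the
Artin--Hasse exponential of $u/z$ times
$\exp(az^{-p}-\sum_{k\ge2}(u/z)^{p^k}/p^k)$, with $a\in\Z_p$. So it is a
unit of $\cA_-$ of norm $1$.

{\bf (Step 3)} Let $f=\sum f_kz^k\in R_u[z^{-1}]$ be a generalized
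eigenvector of $\nabla+u/z$ with eigenvalue $\alpha$. Each entry of $f$
satisfies a differential equation with polynomial coefficients whose
indicial polynomial has rational roots. The resulting recursion gives
$\|f_k\|\le\epsilon^{-c(1+|k|)}$. As $|z'|=p^{-1+o(1)}$, the series $f(z')$
converges in $H\otimes\cA$. We claim that
\begin{equation}\label{eq:extend}
\sfe_u\,\Phi\,f(z')\in z^m\,H\otimes\cA_+\quad
\text{for some integer }m\ge p\alpha-c.
\end{equation}

Choose bases of the $R_u[z^{-1}]$ in which $\nabla+u/z$ is given by rational
Jordan matrices $\Lambda_u$. By Abel's formula, the determinant of the
combined basis is a monomial. So the corresponding vectors
$\sfe_u\Phi f(z')$ form a basis of $H\otimes\cA$, and define a
decomposition $H\otimes\cA=\bigoplus_u\cB_u$. By \eqref{eq:pull}, in this
basis
\begin{equation}\label{eq:Bu}
\nabla+u/z=z\partial_z+p\Lambda_u\quad\text{on }\cB_u .
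\end{equation}
In particular $(z\nabla+u)^p$ has norm at most $|p|r^p<1$ in these
coordinates. Let $P_u\in\Z_p[T]$ be $1$ at $u$ and $0$ at the other
eigenvalues. The projector onto $\cB_u$ is then
\[
\Pi_u=\lim_{k\to\infty}P_u(-z\nabla)^{p^k}.
\]
Since $z\nabla$ preserves $H\otimes\cA_+$, so does $\Pi_u$ (compare
\cite{PS}). Thus $\Pi_u$ is a horizontal idempotent matrix on the disc. Its
value at $0$ is the projector onto $E_u$, so its Taylor series is the
projector onto $R_u$.

For $a\in\Q$, let $\cB_u^a$ be the set of elements of $\cB_u$ which lie in
$H\otimes\cA_+[z^{-1}]$ and have $v_0\ge a$. These subspaces are closed and
stable under $\nabla+u/z$, and their union is dense in $\cB_u$. By
\eqref{eq:Bu}, $\cB_u$ is a completed direct sum of finite-dimensional
generalized eigenspaces $\cB_{u,\gamma}$, with $\gamma\in\Z_p$. For
$T\in\Z_p$, the number $\binom{T-\gamma-1}{p^j-1}$ is congruent modulo $p$
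to $1$ if $T\equiv\gamma$ modulo $p^j$, and to $0$ otherwise. Hence the
projector onto $\cB_{u,\gamma}$ is the pointwise limit
\[
\lim_{j\to\infty}\lim_{k\to\infty}
\binom{\nabla+u/z-\gamma-1}{p^j-1}^{p^k}.
\]
It therefore preserves every $\cB_u^a$. It maps their dense union onto the
finite-dimensional space $\cB_{u,\gamma}$. So the elements of
$\cB_{u,\gamma}$ are meromorphic on the disc, and the non-zero ones have
$v_0=\gamma$. With $\gamma=p\alpha$ this proves \eqref{eq:extend}, because
$v_0$ differs from the order of vanishing by a bounded amount.

{\bf (Step 4)} Let $V\subset H$ be $U$-invariant. Choose a basis
$\phi_i\in V\cap E_{u_i}$ adapted to $v_0$. Lift each $\phi_i$ to a finite
sum $f_i\in R_{u_i}$ of generalized eigenvectors with eigenvalues at least
$v_0(\phi_i)$. Put
\[
\omega=\bigwedge_i\sfe_{u_i}\Phi\,\phi_i,\qquad
\widetilde\omega=\bigwedge_i\sfe_{u_i}\Phi\,f_i(z').
\]
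Since $\|\Phi^{\pm1}\|\le p^{o(1)}$, we have
\[
\|\omega\|=p^{o(1)},\qquad\|\omega-\widetilde\omega\|\le p^{-1+o(1)}.
\]
So some power of $z$ occurs in both series. By Step 2, the exponents in
$\omega$ are at most $p\,v_\infty(V)+c$. By \eqref{eq:extend}, those in
$\widetilde\omega$ are at least $p\,v_0(V)-c$. Letting $p\to\infty$ gives
$\deg V\le0$. This proves semistability.

{\bf (Step 5)} Suppose that $\deg V=0$. The two bounds on the exponents
show that $\omega=z^mP+O(p^{-1+o(1)})$, where $m$ is an integer and $P$ is a
polynomial of degree at most $c$. The coefficients of $P$ lie in $\Q_p$ and
$\|P\|=p^{o(1)}$. So $P$ is integral, and non-zero modulo $p$. Put
$u_V=\tr(U|_V)$. As $V$ is invariant, \eqref{eq:pull} gives
$\|(\nabla+u_V/z)\omega\|\le p^{-1+o(1)}$. Therefore, modulo $p$, the
polynomial $P$ satisfies the Pl\"ucker relations and
\[
(\nabla+u_V/z+m)P=0 .
\]
For a flag of invariant subspaces of degree $0$, the corresponding
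polynomials also satisfy the incidence relations modulo $p$.

These conditions on the unknowns $(P,m)$ define a scheme of finite type
over $\cR$, independent of $p$. If it had no complex point, it would become
empty after inverting one element of $\cR$. We could have inverted that
element at the start, so a complex point exists. Thus $G_q$ has a flag of
subconnections of the same length.

Now take a composition series of $G_q$. By Lemma \ref{lem:basic}(i), it
gives a flag of subspaces of degree $0$ with semistable quotients. If one
quotient were not stable, we could refine this flag. We would obtain a
longer flag of subconnections, which is impossible. \qed

\section{The $tt^*$-geometry over the K\"ahler moduli space}
\label{sec:global}

\subsection{Complete reducibility}
Call $q$ \emph{generic} if its coordinates are real and algebraically
independent over $\Q$. Such points are Zariski dense. We have
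$\nabla^0=z^{-\mu}(z\partial_z-\rho)z^\mu$. So for a subconnection
$G'\subset G_q$ there is a $\rho$-stable subspace $W(G')\subset H$ such that
$\J G'$ and $z^{-\mu-n/2}W(G')$ have the same span over $\C(\!(1/z)\!)$.

\begin{lemma}\label{lem:pure}
Suppose that, for a generic $q$, every subconnection $G'\subset G_q$ has
$v_\infty(E')=0$. Then the quantum connection is completely reducible.
\end{lemma}

\begin{proof}
Let $V\subset H$ be spanned by the components of highest degree of the
elements of $E'$. It is graded and $\rho$-stable, and $\tr(\mu|_V)=0$. By
the hard Lefschetz theorem, it is a submodule for the Lefschetz
$\mathfrak{sl}_2$. Let $V^c$ be a complementary submodule.

By Lemma \ref{lem:basic}(i), $\cL'$ has a basis of elements whose leading
parts for $v_\infty$ are $\phi+O(z)$, where $\phi$ runs over a homogeneous
basis of $V$. Setting $z=1$ in these leading parts gives a basis of
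$W(G')$. So $W(G')$ is the graph of a map $V\to V^c$ which strictly lowers
the degree and commutes with $\rho$. Such a map is zero, by the
representation theory of $\mathfrak{sl}_2$. Thus $W(G')=V$. The polynomial
part of $\J s$ defines a bijection of $H[z]$ which preserves leading parts,
fixes $H$, and maps $\cL'$ onto $V[z]$. Hence $\cL'=V[z]$.

Apply this to the socle of $G_q$. The corresponding $V$ is stable under
complex conjugation and under the Weil operator, since both commute with
$\nabla$. By the Hodge--Riemann relations, the Poincar\'e pairing is
non-degenerate on $V$. Then $V^\perp$ defines a subconnection which meets
the socle in zero. So $V=H$, and $G_q$ is semisimple.

The algebra $\End(G_q)$ is now spanned by idempotents. These are
independent of $z$, because their images and kernels are. By flatness,
the form of this algebra over $\Q(q)$ is stable under
$\partial_\xi+z^{-1}[\xi\circ_q,\,\cdot\,]$ for $\xi\in H^2(X,\Q)$. So it
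commutes with $C$ and has a basis independent of $q$. A complete set of
primitive orthogonal idempotents gives the subspaces $H_a$.
\end{proof}

\subsection{Existence}
\begin{definition}\label{def:admM}
A metric over $\cM$ is \emph{admissible} if it is admissible on the Euler
orbit of every point in some non-empty Zariski open set.
\end{definition}

\begin{theorem}\label{thm:global}
The equations \eqref{eq:tt} have an admissible solution on $\cM$ if and
only if the quantum connection is completely reducible. In that case each
$H_a$ has a unique admissible solution of determinant $1$ in a given
constant frame. Moreover $C$ and the Poincar\'e pairing $g$ are part of a
positive definite Cecotti--Vafa structure on $H\times\cM$, in the sense of
\cite{He} and \cite[Section 2.4]{Ir}.
\end{theorem}

\begin{proof}
Suppose that a solution exists, and choose a generic $q$ at which it is
admissible. For $G'\subset G_q$, Proposition \ref{prop:KH}(ii) gives a
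filtered invariant complement to $E'$. Passing to components of highest
degree, we get a graded direct summand $V$ of $(H,\rho)$. It satisfies the
hard Lefschetz theorem, so $v_\infty(E')=\tr(\mu|_V)=0$. Lemma
\ref{lem:pure} applies.

Conversely, fix a summand $H_a$. Subconnections specialize, so
\eqref{eq:qde} on $H_a$ is irreducible at the geometric generic point of
$\cM$. By Theorem \ref{thm:stable}, $H_a[z]$ is stable there. We can thus
find a non-empty Zariski open set $\cM^\circ$ on which it is stable. We may
also assume that, on $\cM^\circ$, the numbers $\alpha_j$ in
\eqref{eq:adapted} are constant and a long truncation of the basis $e_j$
depends locally holomorphically on $q$.

For $\lambda\ne0$ the algebraic flat bundle $(H_a\times\cM,d+C/\lambda)$ is
irreducible. On a suitable compactification its Deligne--Malgrange
filtration is good, stable, and has vanishing characteristic numbers
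\cite{Ke,MoW}. By the Kobayashi--Hitchin correspondence for good filtered
$\lambda$-flat bundles \cite{MoKH}, the $\lambda$-connection $\lambda d+C$
has a pluri-harmonic metric adapted to this filtration. Choose non-zero
$\lambda_k\to0$, and call these metrics $h_k$. The trace of $C$ on $H_a$ is
exact, so by uniqueness in rank one we may assume $\det h_k=1$. We may
choose the compactifications so that a general Euler orbit meets the
boundary transversally. Then, on a very general orbit, every $h_k$ is
adapted to the Deligne--Malgrange filtration.

By Proposition \ref{prop:limit} in the Appendix, a subsequence of $h_k$
converges in $C^\infty_{\rm loc}(\cM)$ to an admissible metric $h$. The
pluri-harmonic equation for $\lambda d+C$ becomes \eqref{eq:tt} at
$\lambda=0$. Uniqueness follows from Proposition \ref{prop:KH}(i).

The operators $C$ are symmetric for $g$, and $\mu$ is antisymmetric. So we
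can choose the $H_a$ such that $H$ is an orthogonal sum of non-degenerate
summands and hyperbolic pairs. The pairing $g$ identifies $H[z]$ with its
dual, after $z\mapsto-z$. Hence the dual of an admissible solution is an
admissible solution. On a hyperbolic pair we take dual metrics. On a
non-degenerate summand we rescale $h$ so that it equals its dual, which is
possible by uniqueness. Then $Dg=0$, and $h=g(\kappa\,\cdot,\cdot)$ for an
antilinear involution $\kappa$ with $\kappa C\kappa=C^\dagger$.

Let $\mathcal E$ be the vector field generating the Euler flow. Since $h$ is
invariant under rotation,
$z\partial_z+\partial_{\mathcal E}-\partial_{\ov{\mathcal E}}+\mu$ is an
infinitesimal symmetry of the flat family $D+C/z+zC^\dagger$. This family
therefore commutes with
\[
z\partial_z-U/z+\cQ+zU^\dagger,\qquad
\cQ=\partial_{\mathcal E}+\mu-D_{\mathcal E}.
\]
The operator $\cQ$ is antisymmetric for $g$ and Hermitian for $h$, so
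$\kappa\cQ=-\cQ\kappa$. These are the axioms of a Cecotti--Vafa structure.
\end{proof}

\section{Real structures and examples}\label{sec:mirror}

\subsection{Polarizing the quantum connection}
The next theorem says that global polarization depends only on the
differential equation. One does not need to compute the Hodge filtration
of the mirror.

\begin{theorem}\label{thm:hodge}
Let $G'$ be an irreducible subquotient of $G_q$ which contains a Hodge
lattice of full rank. Then this lattice is the one induced by $H[z]$, up to
a power of $z$. In particular the induced lattice is a Hodge lattice.

If $G'=H'[z^{\pm1}]$ with $g|_{H'}$ non-degenerate, then $H'[z]$ has a real
structure which is pure and polarized along the whole Euler orbit, and is
compatible with the Stokes structure.
\end{theorem}

\begin{proof}
A Hodge lattice is semistable by Proposition \ref{prop:KH}. So the first
assertion follows from Theorem \ref{thm:stable} and Lemma
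\ref{lem:basic}(ii). For the second, rescale the harmonic metric to be
compatible with $g$, as in the previous proof. We obtain a Cecotti--Vafa
structure on the orbit whose underlying connection is that of $H'[z]$. Its
flat bilinear pairing equals $g$ at $z=0$, so it is the Poincar\'e pairing
by Schur's lemma. This gives the real structure. A real structure which is
pure and polarized for all large $|t|$ is compatible with the Stokes
structure, by Mochizuki's theorem that nilpotent orbits are mixed TERP
structures \cite{MoT}.
\end{proof}

The quantum period $\varpi(t)$ is the coefficient of $\unit$ in
$\J(1,1/t)\unit$. Let $L$ be its minimal differential operator. The
differential module of $L$ is a subquotient of $G_1$, after a twist by
$z^{n/2}$. If $f$ is a Laurent mirror, we add a constant to $f$ so that
$\varpi(t)=\oint e^{tf}$. The module of $L$ is then also a subquotient of
the localized Fourier--Laplace transform of the Gauss--Manin system of $f$.

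That system underlies a mixed Hodge module \cite{Sai}. So each of its simple
constituents is either supported at a point or is the minimal extension of
a polarizable complex variation of Hodge structure. In the first case the
transform has rank one and obviously contains a Hodge lattice. In the
second case, Sabbah's theorem \cite{Sab} says that the Brieskorn lattice
defined by the Hodge filtration is a Hodge lattice. Theorem
\ref{thm:hodge} now proves Theorem \ref{thm:C}, except for its last
sentence. That sentence follows from the next lemma, which shows that $G_1$
is irreducible when it has rank $n+1$.

Write $N$ for the logarithm of the unipotent part of the monodromy at
$z=\infty$. It corresponds under $\J$ to a multiple of $\rho$.

\begin{lemma}\label{lem:positive}
If $X$ has a positive Laurent mirror, then $N^n\neq0$ on some irreducible
factor of $L$.
\end{lemma}

\begin{proof}
On $\R_{>0}^n$ the function $f$ is proper and has a single critical point
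$x_0$, a non-degenerate minimum. On the compact torus through $x_0$, the
real part of $f$ is maximal only at the translates of $x_0$ by a finite
group of symmetries of $f$. So, as $t\to+\infty$, $\varpi(t)$ is asymptotic
to a non-zero multiple of the stationary phase series at $x_0$. Hence $L$
annihilates this series.

The same series is the expansion, as $t\to-\infty$, of
$I(t)=\int_{\R_{>0}^n}e^{tf}\,d\log x$. Normalize $L$ to be a polynomial in
$t^{-1}$ and $\partial_t$. Then $LI$ is the Laplace transform of an analytic
function on $(f(x_0),\infty)$ whose convergent Puiseux expansion at
$f(x_0)$ is zero. So $LI=0$.

As $t\to0^-$, $I(t)$ grows like $|\log|t||^n$, so $N^nI\ne0$. All solutions
of $L$ are components of $t^\rho\J(t^{c_1},1)\unit$, so $N^nI$ is a multiple
of $\varpi$. Write $L=L_1L_2$ with $L_1$ irreducible. Then $L_2I$ solves
$L_1$, and $N^nL_2I\neq0$ by the minimality of $L$.
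\end{proof}

\subsection{Proof of Corollary \ref{cor:B}}\label{subsec:examples}
(a) At a semisimple point, each block has a formal basis which is
horizontal for $\nabla+u/z$ \cite[Section 2.5]{GGI}. So $v_0$ vanishes on
$E\setminus\{0\}$. For a subconnection we then have
$v_\infty(E')=-\deg E'=0$, and Lemma \ref{lem:pure} applies.

(b) Let $G$ be the connection \eqref{eq:qde} at the geometric generic
point. We show that it is irreducible. A composition series of $G$
specializes, together with the spaces $W$, to a chain of subconnections of
$G_1$. By Lemma \ref{lem:positive}, $G$ thus has a constituent $\cP$ with
$N^n\ne0$. It occurs only once, because $\rho^n$ has rank one.

Let $G'$ be the smallest subconnection having $\cP$ as a constituent, and
$G''$ the largest one not having it. The connection in the direction
$\xi\in H^2(X)$ induces horizontal maps $G'\to G/G'$ and $G''\to G/G''$.
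Both vanish, since $\cP$ is the head of $G'$ and the socle of $G/G''$. So
$W(G')$ and $W(G'')$ are stable under $\partial_\xi+\xi\cup{}$. They depend
algebraically on $q$, so they are preserved by a subgroup of finite index
of the unipotent monodromy. They are therefore stable under $\xi\cup{}$,
and so are ideals of $H$. The first contains a unit, and the second does
not contain the point class. Hence $G'=G$ and $G''=0$, that is, $G=\cP$.

(c) In dimension at most three, $H$ is generated by divisors by the hard
Lefschetz theorem. Positive Laurent mirrors are known for all families
\cite{CCGK,Prz}. \qed

\section{Appendix}
\subsection{The limit $\lambda\to0$}
We keep the notation of the proof of Theorem \ref{thm:global}. The estimate
below adapts Simpson's argument \cite[Section 5]{Si1} to a varying
$\lambda$-connection.

\begin{proposition}\label{prop:limit}
A subsequence of $h_k$ converges in $C^\infty_{\rm loc}(\cM)$ to an
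admissible metric.
\end{proposition}

\begin{proof}
On a curve with coordinate $\tau$, write the $\lambda$-connection as the
pair of operators $P=\partial_{\bar\tau}$ and
$P=\lambda\partial_\tau+C_\tau$. If $P$ lies over the vector field $v$,
define $P^\star$ by $\bar v\,h(a,b)=h(Pa,b)+h(a,P^\star b)$. The harmonic
equation is $K(h):=\sum_P[P,P^\star]=0$. For a solution $h=h_0e^\sigma$ we
have $-K(h_0)=\sum_P[P,e^{-\sigma}[P^\star_0,e^\sigma]]$. This gives the
standard formulas
\begin{align}
(1+|\lambda|^2)\,\partial_\tau\partial_{\bar\tau}\log\tr e^\sigma
&\ge-|K(h_0)|,\label{eq:sub}\\
\tfrac12(1+|\lambda|^2)\,\partial_\tau\partial_{\bar\tau}\tr\sigma^2
&=-\tr(K(h_0)\sigma)+\sum_P
\bigl\langle\Psi(\sigma)[P,\sigma],[P,\sigma]\bigr\rangle.\label{eq:UY}
\end{align}
Here $\Psi(\sigma)$ acts by $(e^{b-a}-1)/(b-a)$ on maps from the
$a$-eigenspace of $\sigma$ to its $b$-eigenspace.

{\bf (Step 1)} Let $q$ vary in a small compact subset of $\cM^\circ$, and
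let $|\lambda|\le1$. The constants $c$ will be uniform in both. On the
Euler orbit of $q$ put $\tau=\log t$ and $y=\Re\tau$. We construct a model
metric $h_0$.

Near $t=0$ we use a constant frame of $H_a$, in which $C_\tau=\rho+O(t)$.
Near $t=\infty$ we use the frame $t^{\alpha_j-\mu}e_j(\lambda/t)$, with $e_j$
truncated at a high order. By \eqref{eq:adapted}, the matrix of
$\D^\lambda$ in this frame has entries
\[
u_jt\,\delta_{ij}-\sum_kN_{ijk}\lambda^{k+1}t^{\alpha_j-\alpha_i-k}
+O(t^{-2}).
\]
Apart from the last term, this matrix is block diagonal. On each block it
is a scalar, plus a constant nilpotent matrix, plus terms decaying like a
power of $|t|$.

At each end, make the nilpotent matrix strictly lower triangular by a
unitary change of frame. At $\infty$, do so separately for each value of
$u_j$ and of $\alpha_j$ modulo $\Z$. Declare the new frame to be orthogonal,
with the $j$th vector of length $|y|^{-j}$. Interpolate between the ends,
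and normalize the determinant to be $1$. The nilpotent parts then have norm
$O(1/|y|)$, so
\[
|K(h_0)|\le c\,(1+y^2)^{-1}.
\]
For $\lambda=0$ the metric $h_0$ has the growth required in Definition
\ref{def:adm}.

{\bf (Step 2)} For very general $q$, write $h_k=h_0e^\sigma$ on the orbit,
with $\lambda=\lambda_k$. Then $\tr\sigma=0$, and $\sigma=o(|y|)$ because
$h_k$ is adapted. Put $M=\max_{y=0}|\sigma|$. By \eqref{eq:sub}, the maximum
principle on each half-cylinder and the mean value inequality give
\begin{equation}\label{eq:bound}
|\sigma|\le cM+c\log(2+|y|),\qquad M\le c+c\int_{|y|\le1}|\sigma| .
\end{equation}
We claim that $M$ is bounded. Otherwise $M\to\infty$ along a sequence with
$k\to\infty$ and $q\to q_\infty\in\cM^\circ$. We may assume that the model
metrics converge.

Integrate \eqref{eq:UY} against cut-off functions of $y/R$. By
\eqref{eq:bound}, the left side contributes $O(R^{-1}\log^2R)$. Letting
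$R\to\infty$ and putting $\upsilon=\sigma/M$, we get
\[
\sum_P\int\bigl\langle M\Psi(M\upsilon)[P,\upsilon],[P,\upsilon]\bigr\rangle
=\int\tr(K(h_0)\upsilon)\le c .
\]
As $M$ grows, $M\Psi(Ma,Mb)$ increases to $1/(a-b)$ if $a>b$, and to
$+\infty$ otherwise. So $\upsilon$ is bounded in $W^{1,2}_{\rm loc}$. By
\eqref{eq:bound}, a weak limit $\upsilon_\infty$ is bounded, trace-free and
non-zero. For the Higgs bundle on the orbit of $q_\infty$ it satisfies
\[
\sum_P\int\bigl\langle\Theta(\upsilon_\infty)[P,\upsilon_\infty],
[P,\upsilon_\infty]\bigr\rangle\le\int\tr(K(h_0)\upsilon_\infty),
\]
for every smooth positive function $\Theta$ with $\Theta(a,b)<1/(a-b)$ when
$a>b$. This is the conclusion of \cite[Lemma 5.4]{Si1}. By
\cite[Lemmas 5.5--5.7]{Si1}, the eigenvalues of $\upsilon_\infty$ are
constant, and one of its spectral projectors defines a proper non-zero
Higgs subbundle of analytic degree $\ge0$. Such a subbundle extends over
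the two punctures, and its analytic degree is its filtered degree
\cite[Section 6]{Si2}. This contradicts stability at $q_\infty$.

By continuity in $q$, we conclude that
\begin{equation}\label{eq:final}
|\sigma|\le c\log(2+|y|),
\end{equation}
uniformly in $k$ and locally uniformly in $q\in\cM^\circ$.

{\bf (Step 3)} In particular, in a constant frame, $\log\tr h_k$ is locally
bounded on $\cM^\circ$. Near any point of $\cM$ there is a family of
parallel discs which fills a neighbourhood, and whose boundaries lie in a
compact subset of $\cM^\circ$. Apply \eqref{eq:sub} on these discs with a
constant $h_0$. It shows that $h_k$ is locally bounded on $\cM$. So is
$h_k^{-1}$, since $\det h_k=1$.

The first derivatives are locally bounded as well. If not, rescaling
coordinate discs at points of almost maximal gradient would give a bounded
non-constant solution of $\bar\partial(h^{-1}\partial h)=0$ on $\C$. This
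is impossible, because $\tr h$ is then subharmonic, and is harmonic only if
$h$ is constant. Elliptic regularity now gives a subsequence which
converges in $C^\infty_{\rm loc}$.

By \eqref{eq:final}, the limit has the required growth on the orbits
through $\cM^\circ$. It is invariant under rotation, by the uniqueness of
the adapted harmonic metric of determinant $1$.
\end{proof}

\end{document}
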